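# The Lin–Zaidenberg conjecture on the number of singular points of a plane curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lin–Zaidenberg conjecture: an irreducible curve in $\mathbb C^2$ with first Betti number $b$ has at most $2b+1$ singular points. We also show that at most $b+4$ of them are not nodes, and that this bound is attained for every large $b$. For cuspidal projective plane curves of genus $g$, we lower Tono's bound $(21g+17)/2$ on the number of cusps to $\min(3g+6,\,2g+15)$. This is sharp for $g=1$, and the slope $2$ is optimal.

## 1. Introduction

We work over $\mathbb C$. A *node* is an ordinary double point, and a *cusp* is any unibranch singular point. A curve is *cuspidal* if all its singular points are cusps. For an irreducible reduced curve $C$ in $\mathbb A^2$ or $\mathbb P^2$ we write:

- $b=b_1(C)$ for the first Betti number of $C$ itself;
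- $n$ for the number of nodes;
- $s$ for the number of all other singular points;
- $N=n+s$.

Lin and Zaidenberg [LZ2] asked whether an irreducible affine plane curve has at most $2b+1$ cusps. The stronger assertion $N\le 2b+1$ is known as the Lin–Zaidenberg conjecture; see [Bo, Conjecture 1.1] and [BZ].

### Previous results

The conjecture was known in the following cases:

- $b=0$, by the Lin–Zaidenberg theorem [LZ1];
- curves homeomorphic to $\mathbb C^*$, by Borodzik and Żołądek [BZ];
- curves with one place at infinity, by Borodzik [Bo], whose bound for these curves is asymptotically $\frac{17}{11}b$.

Tono [T1] proved that a cuspidal curve of genus $g$ in $\mathbb P^2$ has at most $(21g+17)/2=\frac{21}4b+\frac{17}2$ cusps. Orevkov [Or] extended the method to arbitrary affine and projective plane curves. His bounds are linear in $b$ but do not give the conjecture. For $g=0$, Tono's bound was lowered to $6$ by Palka [Pa], and to the sharp value $4$ by Koras and Palka [KP].

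### New results

**Theorem 1.** *Let $C\subset\mathbb A^2$ be an irreducible curve.*

1. *We have $3n+4s\le 6b+6$ and $N\le (7b+6)/4$. In particular $N\le 2b+1$.*
2. *We have $s\le b+4$. In particular $C$ has at most $b+4$ cusps.*
3. *If $b\ge 36$, then $N\le b+2\sqrt b-1$.*

**Theorem 2.** *The bound $s\le b+4$ is attained for every $b\ge1518$, and by a cuspidal curve when such a $b$ is even. For every $b\equiv 36 \pmod{40}$ it is attained by a curve with only ordinary cusps.*

**Theorem 3.** *Let $C\subset\mathbb P^2$ be an irreducible curve. Then $3n+4s\le 6b+24$ and $s\le b+15$. In particular, a cuspidal curve of genus $g$ has at most*
$$\min(3g+6,\ 2g+15)$$
*cusps. A cuspidal curve of genus one has nine cusps if and only if it is dual to a smooth cubic.*

Theorem 3 improves the known bound for every $g\ge1$. For $g=0$ it recovers Palka's bound but not that of [KP]. There are cuspidal curves with $2g+2$ cusps for every $g\geq 1$ (Section 5). We do not claim that the constant $15$ is optimal.

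All the upper bounds come from one family of inequalities. Write $x_+=\max(x,0)$, and let $\chi$ be the topological Euler characteristic.

**Theorem 4.** *Let $S$ be $\mathbb A^2$ or $\mathbb P^2$, and let $C\subset S$ be an irreducible curve with arbitrary singularities. For $0<a\le\frac12$,*
$$a\,\chi(C)+a(1-a)\,n+\Big(a-\tfrac32\big(a-\tfrac16\big)_+^2\Big)s\ \le\ \chi(S).\tag{1}$$

### Method

One case of the proof parallels Tono's idea in his characterization of Orevkov's curves [T2]. On a birational model of the plane he finds a $\mathbb P^1$-fibration whose fibres meet the boundary in few points, and he controls the curve through the degenerate fibres. Palka and Pełka [Pa, PP] obtain such fibrations from the minimal model program for $K+\frac12D$, where $D$ is the total transform of the curve.

We give $C$ a variable weight $a$, and we keep weight $1$ on the line at infinity and on all exceptional curves. Each step of the program then leaves the open part unchanged or removes an affine line of positive weighted Euler characteristic. If the program ends in a fibration, we prove (1) by examining the degenerate fibres, as in Tono's approach. Otherwise we use Langer's orbifold Euler numbers [La].

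## 2. Orbifold Euler numbers

We use the standard terminology of [KM]. A *boundary* is a $\mathbb Q$-divisor with coefficients in $[0,1]$. We abbreviate log canonical to lc, and divisorially log terminal to dlt. A surface underlying a dlt pair has only quotient singularities and is $\mathbb Q$-factorial.

For a constructible function $\varphi$ on a variety $V$, put
$$\int_V\varphi=\sum_c c\,\chi(\varphi^{-1}(c)).$$
This integral is additive in $V$ and can be computed fibrewise along a morphism.

Let $\Delta$ be a boundary on a normal surface $X$. Langer defines local numbers $e(x;X,\Delta)$, which depend only on the analytic germ. At a smooth point of $X$ outside $\Delta$ the number is $1$. At a point where both $X$ and $\operatorname{Supp}\Delta$ are smooth, it is $1$ minus the coefficient of $\Delta$. For projective $X$, set
$$e_{\rm orb}(X,\Delta)=\int_X e(\,\cdot\,;X,\Delta).$$

We use the following results of [La], numbered as in the arXiv version.

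**(L1)** (Theorem 0.1.) If $X$ is projective, $(X,\Delta)$ is lc, and a multiple of $K_X+\Delta$ is effective, then $3e_{\rm orb}(X,\Delta)\ge (K_X+\Delta)^2$.

**(L2)** (0.2.3.) If $(\mathbb C^2,D)$ is lc at $0$, then $\operatorname{mult}_0D\le2$ and
$$e(0;\mathbb C^2,D)\le(1-\tfrac12\operatorname{mult}_0D)^2.$$

**(L3)** (Lemma 7.1, the local form of Corollary 3.7.) Let $f:(X',x')\to(X,x)$ be a finite map of germs. If $K_{X'}+\Delta'=f^*(K_X+\Delta)$ for boundaries $\Delta,\Delta'$, then $e(x';X',\Delta')=\deg f\cdot e(x;X,\Delta)$.

**(L4)** (Theorem 8.3 and Section 9; the values are also tabulated in [MK, Appendix A].) For $\Gamma=\{y^2=x^q\}$ with $q\ge2$, and $0<a\le\frac12$,
$$e(0;\mathbb C^2,a\Gamma)=1-2a+\frac{\big(1-q(\frac12-a)\big)_+^2}{2q}.$$

**(L5)** (Section 3, in particular Theorem 3.6, and Theorem 4.11.) Let $(X,\Delta)$ be projective and lc. There are a finite Galois cover $\gamma:Y\to X$ with $Y$ normal and a Galois-equivariant reflexive sheaf $\mathcal E$ of rank two on $Y$, the pull-back of the logarithmic $1$-forms along $\Delta$, such that
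$$c_1(\mathcal E)=\gamma^*(K_X+\Delta),\qquad c_2(\mathcal E)=\deg\gamma\cdot e_{\rm orb}(X,\Delta).$$
No reflexive subsheaf of rank one of $\mathcal E$ has Iitaka dimension two.

The number $c_2(\mathcal E)$ is defined through asymptotic Riemann–Roch. Put $\mathcal E_m=(S^{2m}\mathcal E\otimes(\det\mathcal E)^{-m})^{\vee\vee}$. The only property of $c_2$ that we need is
$$\liminf_{m\to\infty}\frac{\chi(Y,\mathcal E_m)}{m^3}\ \ge\ \frac{c_1(\mathcal E)^2-4c_2(\mathcal E)}3,\tag{2}$$
where $\chi(Y,\cdot)$ is the coherent Euler characteristic.

To see (2), take a resolution $g:\tilde Y\to Y$ and a vector bundle $\mathcal F$ with $(g_*\mathcal F)^{\vee\vee}=\mathcal E$. In the notation of [La, 1.2, 1.3, 1.7],
$$\chi(Y,\mathcal E_m)=\chi(\tilde Y,\mathcal F_m)+\sum_y\chi(y,\mathcal F_m).$$
The first term is $\frac13(c_1(\mathcal F)^2-4c_2(\mathcal F))m^3+O(m^2)$. By definition,
$$\liminf\frac{\chi(y,\mathcal F_m)}{m^3}=\frac{4c_2(y,\mathcal F)-c_1(y,\mathcal F)^2}3.$$
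The Chern numbers of $\mathcal E$ are those of $\mathcal F$ minus the local ones, so (2) follows.

**Lemma 5.** *If $(X,\Delta)$ is dlt and $x\in\lfloor\Delta\rfloor$, then $e(x;X,\Delta)\le0$.*

*Proof.* Write $(X,x)=(\mathbb C^2,0)/G$, with $G$ acting freely off the origin. By (L3) we may replace the germ by an lc germ $(\mathbb C^2,D)$ with $0\in\lfloor D\rfloor$. The curve $\lfloor D\rfloor$ is smooth or nodal, so in suitable coordinates $D=\{u=0\}+D'$.

Let $f(u,v)=(u^r,v)$ and $D_r=\{u=0\}+f^*D'$. Then $D_r$ is a boundary and $K+D_r=f^*(K+D)$, so $(\mathbb C^2,D_r)$ is lc. By (L3) and (L2),
$$r\,e(0;\mathbb C^2,D)=e(0;\mathbb C^2,D_r)\le1.$$
Let $r\to\infty$. ∎

Put
$$\eta(a)=1-2a+\tfrac32\big(a-\tfrac16\big)_+^2.$$

**Lemma 6.** *Let $0<a\le\frac12$ be rational, and let $\Gamma$ be a reduced singular curve germ with $(\mathbb C^2,a\Gamma)$ lc. Then $e(0;\mathbb C^2,a\Gamma)$ equals $(1-a)^2$ if $\Gamma$ is a node, and is at most $\eta(a)$ otherwise.*

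*Proof.* The expression in (L4) is non-increasing in $q$. It equals $(1-a)^2$ for $q=2$ and $\eta(a)$ for $q=3$. This settles double points.

If the multiplicity is at least three, (L2) gives the bound $(1-\frac32a)^2$. For $a\le\frac49$ this is at most $1-2a\le\eta(a)$. For $\frac49\le a\le\frac12$ it is at most $\frac19$, whereas $\eta(a)=(5-6a)^2/24\ge\frac16$. ∎

For reduced boundaries, the next lemma goes back to Keel and McKernan [KMc, §9]. We include a proof for arbitrary coefficients, by Bogomolov's argument.

**Lemma 7.** *Let $X$ be a $\mathbb Q$-factorial normal projective surface of Picard number one. If $(X,\Delta)$ is lc and $-(K_X+\Delta)$ is ample, then $e_{\rm orb}(X,\Delta)\ge0$.*

*Proof.* Take $Y$ and $\mathcal E$ as in (L5), and write $c_i=c_i(\mathcal E)$. Then $H=-c_1$ is ample. We must show that $c_2\ge0$.

*Suppose that $\mathcal E$ is slope semistable with respect to $H$.* By Flenner's restriction theorem [HL, Theorem 7.1.1], $\mathcal E$ is semistable on a general curve $\Gamma\in|lH|$, for $l$ large and divisible. Hence $\mathcal E_m|_\Gamma$ is semistable of degree $0$ and rank $2m+1$.

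A semistable bundle of slope $\mu$ on $\Gamma$ has no sections if $\mu<0$. Otherwise it has $h^0\le(\mu+1)\cdot\text{rank}$. So for any fixed Cartier divisor $A$,
$$h^0(\mathcal E_m(A))\le\sum_{i\ge0}h^0\big(\mathcal E_m(A-i\Gamma)|_\Gamma\big)=O(m).$$
Choose $A$ with $\omega_Y\subset\mathcal O(A)$. Since $\mathcal E_m$ is self-dual, Serre duality also gives $h^2(\mathcal E_m)=O(m)$. Thus $\chi(Y,\mathcal E_m)\le O(m)$, and (2) yields $4c_2\ge c_1^2>0$.

*Suppose that $\mathcal E$ is unstable.* Its maximal destabilizing subsheaf $\mathcal O(\Lambda)$ is saturated and Galois invariant. Hence $(\deg\gamma)\Lambda\sim\gamma^*\gamma_*\Lambda$. So $\Lambda$ is $\mathbb Q$-Cartier and $\Lambda\equiv\lambda c_1$ for some rational $\lambda$.

Since $c_1\cdot H<0$, instability gives $\lambda<\frac12$. If $\lambda<0$, then $\Lambda$ is ample, contrary to (L5). Thus $0\le\lambda<\frac12$.

Outside a finite set, $\mathcal E$ is an extension of $\mathcal O(c_1-\Lambda)$ by $\mathcal O(\Lambda)$. Hence $\mathcal E_m$ has a filtration whose quotients are subsheaves of finite colength in $\mathcal O(j(2\Lambda-c_1))$, for $-m\le j\le m$. By Riemann–Roch,
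$$\chi(Y,\mathcal E_m)\le\sum_{j=-m}^m\chi\big(Y,\mathcal O(j(2\Lambda-c_1))\big)=\tfrac13(1-2\lambda)^2c_1^2\,m^3+O(m^2).$$
Now (2) gives $c_1^2-4c_2\le(1-2\lambda)^2c_1^2\le c_1^2$, so $c_2\ge0$. ∎

## 3. The main inequality

Fix $S\in\{\mathbb A^2,\mathbb P^2\}$, an irreducible curve $C\subset S$, and a rational number $a\in(0,\frac12]$. Write $m_p=\operatorname{mult}_pC$, with $m_p=0$ for $p\notin C$.

Call a function $\varphi:S\to\mathbb R$ an *admissible weight* if $\varphi=1$ off $C$, $\varphi=1-a$ at smooth points of $C$, and the following hold at every singular point $p$:

- **(W1)** $\varphi(p)\ge0$ and $\varphi(p)\ge1-am_p$;
- **(W2)** $\varphi(p)\ge e(p;S,aC)$ if $(S,aC)$ is lc at $p$.

Note that (W1) then holds at every point of $S$.

**Proposition 8.** *Every admissible weight satisfies $\int_S\varphi\ge0$. Equivalently,*
$$a\chi(C)+\sum_{p\in\operatorname{Sing}C}\big(1-a-\varphi(p)\big)\le\chi(S).\tag{3}$$

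The following lemma describes both the contracted curves and the fibres that will occur in the proof.

**Lemma 9.** *Let $(X,B+a\Gamma)$ be a projective dlt surface pair, where $B$ is reduced and $\Gamma\not\subset B$ is an irreducible curve. Assume that $U=X\setminus B$ is smooth. Let $E\not\subset B$ be an irreducible curve that meets $B$ and satisfies*
$$E^2\le0,\qquad (K_X+B+a\Gamma)\cdot E<0.$$
*Then $E\cap U\cong\mathbb A^1$. If $E\neq\Gamma$, then also $a\sum_{p\in E\cap U}\operatorname{mult}_p\Gamma<1$.*

*Proof.* Let $\nu:\tilde E\to E$ be the normalization. Adjunction gives
$$(K_X+B+E)\cdot E=2g(\tilde E)-2+\deg\mathrm{Diff},$$
where the different $\mathrm{Diff}$ records the poles of the Poincaré residue. Over a point $p\in E\cap U$ it has degree $2\delta_p(E)$.

We claim that its coefficient is at least $1$ at each point of $\nu^{-1}(B)$. Pass to a local quotient chart $\mathbb C^2$, as in Lemma 5. There $B$ has an equation $uw=0$, where $u,v$ are coordinates and $w$ is holomorphic. Let $h=0$ be the reduced equation of the preimage of $E$. The residue of $du\wedge dv/(uwh)$ is $\pm du/(uwh_v)$, which has a pole of order at least one on each normalized branch of $h=0$. Under a finite map of smooth curve germs, an $l$-canonical form has a pole of order at least $l$ if and only if its pull-back does. This proves the claim.

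Put $M=a\sum_{p\in E\cap U}\operatorname{mult}_p\Gamma$ if $E\ne\Gamma$, and $M=0$ if $E=\Gamma$. In both cases the hypotheses give $(K_X+B+E)\cdot E+M<0$. Therefore
$$2g(\tilde E)+\#\nu^{-1}(B)+2\sum_{p\in E\cap U}\delta_p(E)+M<2.$$
Since $\nu^{-1}(B)$ is not empty, it is a single point. It follows that $g(\tilde E)=0$, that $E\cap U$ is smooth, and that $M<1$. ∎

### Proof of Proposition 8

**Step 0: a trivial case.** Suppose that $C$ has an open subset isomorphic to $\mathbb A^1$. If $S=\mathbb A^2$, this subset is all of $C$, and $\int_S\varphi=1-a$. If $S=\mathbb P^2$, its complement in $C$ is one point $p$, and $\int_S\varphi=1+(1-a)+\varphi(p)$. Both values are positive. So we may assume:

$(*)$ *No open subset of $C$ is isomorphic to $\mathbb A^1$.*

**Step 1: the models.** Let $L$ be the line at infinity if $S=\mathbb A^2$, and let $L=0$ if $S=\mathbb P^2$. Take a log resolution of $(\mathbb P^2,L+a\overline C)$. Give it the boundary consisting of the strict transform of $L+a\overline C$ and all exceptional curves with coefficient $1$.

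Run the minimal model program over $\mathbb P^2$ [KM, §3.7]. We obtain a birational morphism $\pi:X_0\to\mathbb P^2$ and a dlt pair $(X_0,\Delta_0)$ with
$$\Delta_0=B_0+aC_0,\qquad K_{X_0}+\Delta_0\ \ \pi\text{-nef}.$$
Here $C_0$ is the strict transform of $\overline C$, and $B_0$ is the sum of the strict transform of $L$ and all $\pi$-exceptional curves. The components of $B_0$ are linearly independent modulo numerical equivalence.

The map $\pi$ identifies $U_0=X_0\setminus B_0$ with the complement of a finite set in $S$. Since $\varphi\ge0$,
$$\int_S\varphi\ge\int_{U_0}\varphi.\tag{4}$$

Now run the absolute $(K_{X_0}+\Delta_0)$-minimal model program
$$X_0\to X_1\to\dots\to X_r.$$
Write $\psi_i:X_0\to X_i$ for the composite, $\Delta_i=B_i+aC_i$ for the push-forward of $\Delta_0$, and $U_i=X_i\setminus B_i$. Each pair $(X_i,\Delta_i)$ is dlt. The map $X_i\to X_{i+1}$ contracts one irreducible curve $E_i$, with $E_i^2<0$ and $(K_{X_i}+\Delta_i)\cdot E_i<0$.

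At the end, one of the following holds:

- **(a)** $K_{X_r}+\Delta_r$ is nef.
- **(b)** $X_r$ has Picard number one and $-(K_{X_r}+\Delta_r)$ is ample.
- **(c)** There is a $\mathbb P^1$-fibration $X_r\to\mathbb P^1$ with irreducible fibres, on which $K_{X_r}+\Delta_r$ has negative degree.

**Step 2: each $E_i$ is contracted to a point of $B_{i+1}$.** We argue by induction on $i$. Assume the statement for all earlier steps. Then $\psi_i^{-1}(B_i)$ contains $B_0$ and every $\psi_i$-exceptional curve. Thus $U_i$ is identified with an open subset of $U_0\subset\mathbb P^2$. In particular:

$(**)$ *Every complete curve in $U_i$ has positive self-intersection.*

By $(**)$, the curve $E_i$ meets $B_i$. So the statement can fail only if $E_i$ is a connected component of $B_i$. Suppose that it is, and put $Z=\psi_i^{-1}(E_i)$.

Then $Z$ is a connected component of $\psi_i^{-1}(B_i)$. Hence any component of $B_0$, and any $\psi_i$-exceptional curve, either lies in $Z$ or is disjoint from $Z$. Also, $\psi_{i+1}$ contracts $Z$, so the intersection form on $Z$ is negative definite.

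If a component $G$ of $Z$ were not $\pi$-exceptional, then $\pi^*\pi_*G$ would be supported on $Z$ and would have positive square. So all components of $Z$ are $\pi$-exceptional.

Let $G$ be the first component of $Z$ contracted by the program, say $\psi_j(G)=E_j$. All curves contracted earlier are disjoint from $Z$. Therefore
$$(K_{X_0}+\Delta_0)\cdot G=(K_{X_j}+\Delta_j)\cdot E_j<0.$$
This contradicts $\pi$-nefness and completes the induction.

Consequently $U_{i+1}=U_i\setminus E_i$, every $U_i$ is an open subset of $S$, and $(**)$ holds for all $i\le r$.

**Step 3: the integral does not increase.** If $E_i\subset B_i$, then $U_{i+1}=U_i$. Otherwise Lemma 9 gives $E_i\cap U_i\cong\mathbb A^1$. By $(*)$ we have $E_i\ne C_i$, so the curve $C$ is never contracted. By (W1) and Lemma 9,
$$\int_{E_i\cap U_i}\varphi=1-\sum_{p\in E_i\cap U_i}(1-\varphi(p))\ \ge\ 1-a\sum_{p\in E_i\cap U_i}m_p\ >0.\tag{5}$$
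Hence
$$\int_{U_0}\varphi\ge\int_{U_r}\varphi.\tag{6}$$

**Step 4: cases (a) and (b).** In case (a), log abundance for surfaces [Fu] says that the nef log canonical divisor $K_{X_r}+\Delta_r$ is semiample. So (L1) gives $e_{\rm orb}(X_r,\Delta_r)\ge0$. In case (b), Lemma 7 gives the same inequality.

On $B_r$, the local Euler number vanishes outside a finite set, and it is nonpositive on that set by Lemma 5. On $U_r$, it equals $\varphi$ outside $\operatorname{Sing}C$. At the finitely many points of $U_r\cap\operatorname{Sing}C$ the pair is lc, so the local Euler number is at most $\varphi$ by (W2). Thus
$$\int_{U_r}\varphi\ge e_{\rm orb}(X_r,\Delta_r)\ge0.$$
Together with (4) and (6), this proves the proposition in these cases.

**Step 5: the fibres in case (c).** Let $\beta:X_0\to\mathbb P^1$ be the induced fibration, and let $F_t$ be the reduced fibre of $X_r$ over $t$.

If $F_t\not\subset B_r$, then $F_t$ meets $B_r$ by $(**)$. Lemma 9 then gives $F_t\cap U_r\cong\mathbb A^1$, and $F_t\ne C_r$ by $(*)$. So (5) also holds with $F_t\cap U_r$ in place of $E_i\cap U_i$.

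In particular, $C_0$ is not contained in a fibre. Put $k=C_0\cdot\beta^*t$, which does not depend on $t$. For every $t$,
$$\sum_{p\in U_0\cap\beta^{-1}(t)}m_p\le k.\tag{7}$$

Set $I(t)=\int_{U_0\cap\beta^{-1}(t)}\varphi$. For general $t$, the curve $U_0\cap\beta^{-1}(t)$ is an affine line meeting $C$ in $k$ smooth points. So $I(t)=1-ak$ for general $t$, and $1-ak>0$ by Lemma 9.

For arbitrary $t$, the set $U_0\cap\beta^{-1}(t)$ is the disjoint union of $F_t\cap U_r$ and of the sets $E_i\cap U_i$ lying over $t$. By (5) and (7), each nonempty piece contributes at least $1-ak$. Therefore $I(t)\ge1-ak$, unless $\beta^{-1}(t)\subset B_0$, in which case $I(t)=0$.

At most one fibre lies in $B_0$, since two such fibres would give a numerical relation among the components of $B_0$. Integrating over the base,
$$\int_{U_0}\varphi=2(1-ak)+\sum_t\big(I(t)-(1-ak)\big)\ge1-ak>0.$$
By (4), the proposition follows. ∎

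## 4. Proofs of the upper bounds

**Proof of Theorem 4.** For rational $a$, put $\varphi=(1-a)^2$ at the nodes and $\varphi=\eta(a)$ at the other singular points. Both values are at least $1-2a\ge0$, so (W1) holds. Lemma 6 gives (W2). With this weight, (3) is exactly (1). The inequality extends to real $a$ by continuity. ∎

We record two consequences. Taking $a=\frac12$ in (1) gives
$$3n+4s\le12\chi(S)-6\chi(C).\tag{8}$$
We also have
$$\chi(C)+s\le6\chi(S)-1.\tag{9}$$
To prove (9), suppose that $\chi(C)+s\ge6\chi(S)$. Put $a=\frac16+\varepsilon$ in (1) and drop the nonnegative term $a(1-a)n$. This gives $6\chi(S)\,\varepsilon\le\frac32s\,\varepsilon^2$, which is false for small $\varepsilon>0$.

**Proof of Theorem 1.** Here $\chi(S)=1$ and $\chi(C)=1-b$. The curve $C$ is obtained from its connected normalization by identifying points, and each node adds one to the first Betti number. So $n\le b$.

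Inequality (8) reads $3n+4s\le6b+6$. Hence
$$4N=(3n+4s)+n\le7b+6<4(2b+2),$$
which gives $N\le2b+1$.

Inequality (9) reads $s\le b+4$.

If $b\ge36$, take $a=1/\sqrt b\le\frac16$ in (1) and divide by $a$. We get
$$1-b+N\le\frac1a+an\le2\sqrt b.\qquad∎$$

**Proof of Theorem 3.** Here $\chi(S)=3$ and $\chi(C)=2-b$. So (8) and (9) read $3n+4s\le6b+24$ and $s\le b+15$. For a cuspidal curve, $n=0$ and $b=2g$, which gives the stated bound.

Now let $C$ be cuspidal of genus one, and take $a=\frac12$. By (L4), the local Euler number is $\frac16$ at an ordinary cusp and at most $\frac1{10}$ at any other cusp of multiplicity two. By (L2), it is at most $\frac1{16}$ at an lc point of higher multiplicity.

So the weight equal to $\frac16$ at ordinary cusps and $\frac1{10}$ at all other cusps is admissible. If there are $s'$ ordinary cusps and $s''$ others, (3) gives
$$\tfrac13s'+\tfrac25s''\le3.$$
If $s'+s''=9$, this forces $s''=0$. The genus formula then gives $\deg C=6$. By Plücker's formula the dual curve has degree $30-27=3$. It has genus one, so it is a smooth cubic.

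Conversely, the dual of a smooth cubic has nine ordinary cusps and no other singular points. ∎

## 5. Sharpness

The complex reflection group $G_{32}\subset GL_4(\mathbb C)$ has degrees $12,18,24,30$. It has $40$ reflecting hyperplanes $\{\ell_i=0\}$, each with pointwise stabilizer of order $3$. It is a Shephard group whose associated Coxeter group is the symmetric group $\mathfrak S_5$.

Orlik and Solomon [OS] proved that a Shephard group and its Coxeter group have the same discriminant in suitable basic invariants. For $G_{32}$ this means that there are homogeneous polynomials $f_2,\dots,f_5$ on $\mathbb C^4$, with $\deg f_i=6i$, which define a finite map $\mathbb C^4\to\mathbb C^4$ and satisfy
$$\operatorname{disc}_yP_v=\prod_{i=1}^{40}\ell_i(v)^3,\qquad P_v(y)=y^5+f_2(v)y^3+f_3(v)y^2+f_4(v)y+f_5(v).$$

**Proof of Theorem 2.** By finiteness, the set of $v$ for which $P_v$ has fewer than four distinct roots has codimension two. Choose a general affine line $v(t)=v_0+tv_1$. It avoids this set, satisfies $\ell_i(v_1)\ne0$ for all $i$, and meets the hyperplanes at distinct parameters $t_1,\dots,t_{40}$. We may assume $t_1=0$.

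For integers $1\le j\le m$, put
$$q(x)=c\,x^j(x-1)(x-2)\cdots(x-(m-j)).$$
Choose $c\neq0$ so that none of $t_2,\dots,t_{40}$ is a critical value of $q$. Let
$$F(x,y)=P_{v(q(x))}(y),\qquad C=\{F=0\}\subset\mathbb A^2.$$

*Singular points.* The discriminant of $F$ in $y$ is a nonzero constant times $\prod_i(q(x)-t_i)^3$. It has
$$\sigma=40m-j+1$$
distinct zeros. The zero $x=0$ has order $3j$, and all the others have order $3$.

Over each zero, $F$ has one double root and three simple roots. By Weierstrass preparation, the double root is a singular point of type $w^2=z^{3j}$ over $x=0$, and of type $w^2=z^3$ over the other zeros. There are no further singular points. Counting points in the fibres of the projection to the $x$-line gives
$$s=\sigma,\qquad\chi(C)=5-\sigma.$$

*Irreducibility.* The polynomial $P_{v_1}$ has distinct roots. So, as $x\to\infty$, the five roots of $F(x,\cdot)$ divided by $x^{6m}$ tend to distinct limits.

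Suppose $F=F_1F_2$, with the factors monic in $y$ of positive degrees $d_1,d_2$. Their resultant is then a polynomial in $x$ of degree $6md_1d_2\ge24m$. Components cannot meet at a unibranch point, so the resultant vanishes only at $x=0$. Its square divides the discriminant, so its degree is at most $3j/2<24m$. This is a contradiction.

Thus $C$ is irreducible, $b=1-\chi(C)=\sigma-4$, and $s=b+4$.

*The values of $b$.* As $j$ varies, $\sigma$ takes every integer value in $[39m+1,\,40m]$. For $m\ge39$ these intervals cover all integers $\sigma\ge1522$, that is, all $b\ge1518$. If $b$ is even, then $j$ is odd and $C$ is cuspidal. If $j=1$, all singular points are ordinary cusps and $b=40m-4$, for any $m\ge1$. ∎

Theorems 1 and 2 show that, for $b\ge1518$, the largest possible number of singular points of an irreducible affine plane curve lies between $b+4$ and $b+2\sqrt b-1$. It is therefore asymptotic to $b$.

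Finally, let $h(x)$ be a polynomial with $2g+1$ simple roots and no others, where $g\ge1$. The projective closure of $y^2=h(x)^3$ is a cuspidal curve of genus $g$. It has $2g+1$ cusps in the affine plane and one at infinity. By Theorem 3, the largest number of cusps of a cuspidal plane curve of genus $g$ therefore lies between $2g+2$ and $2g+15$.
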